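# Quasi-isometric rigidity of Lie foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the leaves of a Lie foliation on a closed manifold have universal covers quasi-isometric to a symmetric space $X$ of non-compact type. If $X$ has no hyperbolic plane factor, we prove that a finite cover of the foliation is a faithful pullback of a homogeneous one. This answers a question of Meigniez and Nozawa. We also allow hyperbolic plane factors under an irreducibility condition, and we obtain a smooth conjugacy when the leaves are locally symmetric. Finally, answering another of their questions, we construct a non-homogeneous minimal Lie foliation whose leaves are all isometric to the Poincaré disk.

## 1. Introduction

Let $\mathcal F$ be a $G$-Lie foliation on a closed connected manifold $M$. Without loss of generality $G$ is simply connected. Put $\Gamma=\pi_1M$. By Fedida's theorem there are a homomorphism $h:\Gamma\to G$ and an $h$-equivariant fibre bundle $D:\widetilde M\to G$ whose fibres $L_g=D^{-1}(g)$ are the universal covers of the leaves. Every leaf has fundamental group $\ker h$. The foliation is minimal exactly when the *holonomy group* $h(\Gamma)$ is dense.

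A *homogeneous* foliation is the foliation of a manifold $\Lambda\backslash T/K$ defined by a surjection of Lie groups $T\to G$, a uniform lattice $\Lambda<T$, and a compact subgroup $K$ of the kernel with $T/K$ connected. A pullback of a foliation by a transverse map is *faithful* if the preimage of each leaf is a single leaf. Faithful pullbacks preserve the holonomy group.

Throughout, $X=X_1\times\dots\times X_k$ is a symmetric space of non-compact type, with irreducible factors scaled so that homothetic factors are isometric. Put $H=\operatorname{Isom}(X)$, and write $\mathbf H^2$ for the real hyperbolic plane.

### Previous results

Zimmer [Zi] showed that a minimal Lie foliation with leaves isometric to $X$ is a pullback of a homogeneous one if every factor has rank at least two. The strongest results I know are those of Meigniez and Nozawa, for minimal $\mathcal F$:

* If the leaves are locally isometric to $X$ for a continuous metric, and $X$ has no factor $\mathbf H^2$, then a finite cover of $\mathcal F$ is homogeneous [MN, Theorem 2.3].
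* If the $L_g$ are quasi-isometric to $X$, and $X$ has **no real or complex hyperbolic factor**, then a finite cover of $\mathcal F$ is a faithful pullback of a homogeneous foliation [MN, Theorem 2.6].

Both conclusions fail for $X=\mathbf H^2$, by an example of Hector, Matsumoto and Meigniez [HMM] whose leaves are not simply connected. Meigniez and Nozawa ask whether their second theorem allows the other real and complex hyperbolic factors (Problem 3). They also ask whether a minimal Lie foliation with leaves *isometric* to $\mathbf H^2$ must be homogeneous (Problem 1).

Related results are the Mostow rigidity theorem for solenoidal manifolds in [AMV], where hyperbolic metrics are given, and the rigidity theorem for approximate groups in [BH], where every quasi-isometry is close to an isometry.

### New results

If $L_e$ is quasi-isometric to $X$, there is a natural homomorphism $\theta$ from $\Gamma$ to the group $\mathrm{QI}(X)$ of quasi-isometries modulo bounded distance (§2). The finite-index subgroup $\Gamma_i$ preserving the factor $X_i$ has a homomorphism $\theta_i:\Gamma_i\to\mathrm{QI}(X_i)$. Call a factor $X_i=\mathbf H^2$ *non-discrete* if there are $\gamma_n\in\Gamma_i$ with
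$$h(\gamma_n)\to e,\qquad \theta_i(\gamma_n)\ne \mathrm{id},\qquad \theta_i(\gamma_n)\to \mathrm{id}\ \text{ uniformly on }\partial X_i .$$
For trivial $G$ this is the condition in Mostow's strong rigidity theorem [Mo].

**Theorem 1.** *Let $\mathcal F$ be a $G$-Lie foliation, not necessarily minimal, with $L_e$ quasi-isometric to $X$. Assume one of the following:*

* *(a) $X$ has no factor $\mathbf H^2$;*
* *(b) more generally, every factor $\mathbf H^2$ is non-discrete;*
* *(c) $\mathcal F$ is minimal, $G$ has simple Lie algebra, the leaves have finite fundamental group, and $X\neq\mathbf H^2$.*

*Then:*

1. *There is $\rho:\Gamma\to H$ such that $(\rho,h)$ has finite kernel and its image is a uniform lattice in $H\times G$. There is a smooth $\rho$-equivariant map $u:\widetilde M\to X$ that is a quasi-isometry on every $L_g$, with uniform constants.*
2. *A finite cover of $(M,\mathcal F)$ is a faithful pullback of a homogeneous foliation $\Lambda\backslash(X\times G)$.*
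3. *Suppose that $M$ has a continuous metric whose restriction to each leaf is smooth and locally isometric to $X'$, where $X'$ is $X$ with its factors rescaled. Then $(\rho,h)$ is injective, and $(M,\mathcal F)$ itself is smoothly conjugate to the homogeneous foliation $\Gamma\backslash(X\times G)$.*

Case (a) contains both theorems of [MN] and solves their Problem 3. Cases (b) and (c) are new even for locally symmetric leaves. For example, every minimal $\widetilde{\mathrm{SL}}_2(\mathbb R)$-Lie foliation with leaves isometric to $(\mathbf H^2)^k$, $k\ge2$, is homogeneous.

The question quoted from Problem 1 has a negative answer.

**Theorem 2.** *There is a minimal $(\mathbb R\times \mathrm{SU}(2))$-Lie foliation on a closed $6$-manifold whose leaves are all isometric to $\mathbf H^2$, for a continuous leafwise smooth metric, and which has no finite cover that is homogeneous or a faithful pullback of a homogeneous foliation.*

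I do not settle the case of leaves isometric to $\mathbf H^2$ with $G$ simple and non-compact.

The main tool is Theorem 5, which extends the theorems of Tukia [Tu] and Chow [Ch] to groups that are not assumed uniformly quasiconformal. The difficulty is that distortion is bounded only on the sets $h^{-1}(C)$ with $C$ compact, and these sets are not subgroups.

## 2. Controlled quasi-actions

Fix $o=(o_i)\in X$. A $\lambda$-quasi-isometry is one whose constants are all at most $\lambda$. We use the following facts, where $\lambda'$ depends only on $\lambda$ and $X$.

**(F1)** A $\lambda$-quasi-isometry of $X$ is within $\lambda'$ of a product of $\lambda'$-quasi-isometries of the factors, composed with a permutation of isometric factors [KL1, Theorems 1.1.2 and 1.1.3; Mo].

**(F2)** If $X_i$ is neither real nor complex hyperbolic, each $\lambda$-quasi-isometry of $X_i$ is within $\lambda'$ of a unique isometry [KL1, Pa].

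**(F3)** If $X_i$ has rank one, $\mathrm{QI}(X_i)$ embeds in $\operatorname{Homeo}(\partial X_i)$, and two $\lambda$-quasi-isometries with the same boundary map are within $\lambda'$. Call a family of boundary maps *uniform* if it comes from $\lambda$-quasi-isometries for one $\lambda$. The closure of a uniform family is uniform. A uniform family is relatively compact if and only if its quasi-isometries move $o_i$ a bounded amount, or equivalently it keeps some triple in a compact set of distinct triples. If $\phi_n$ is uniform, $\phi_n o_i\to\xi\in\partial X_i$ and $\phi_n^{-1}o_i\to\eta$, then $\phi_n\to\xi$ on $\partial X_i\setminus\{\eta\}$. These are standard consequences of the Morse lemma; see [DK].

In particular, two $\lambda$-quasi-isometries of $X$ at finite distance are within $\lambda'$.

Let $h:\Gamma\to G$ be any homomorphism from a countable group to a second countable locally compact group. Write $\Gamma[C]=h^{-1}(C)$. We consider maps $\hat\gamma:X\to X$, $\gamma\in\Gamma$, subject to the following conditions.

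**(Q1)** For each compact $C\subset G$ there is $\lambda$ such that, for $\beta,\gamma\in\Gamma[C]$, the map $\hat\gamma$ is a $\lambda$-quasi-isometry and $d(\widehat{\beta\gamma},\hat\beta\hat\gamma)\le\lambda$.

**(Q2)** For some compact $C_0$ and some $R_0$, the set $\{\hat\gamma o:\gamma\in\Gamma[C_0]\}$ is $R_0$-dense.

**(Q3)** For each compact $C$ and each $R$, only finitely many $\gamma\in\Gamma[C]$ satisfy $d(\hat\gamma o,o)\le R$.

Condition (Q1) gives a homomorphism $\theta:\Gamma\to\mathrm{QI}(X)$, and (F1) then defines $\Gamma_i$ and $\theta_i$. The three conditions survive conjugation by a quasi-isometry. They also pass to finite-index subgroups: for (Q2), use finitely many right coset representatives and enlarge $C_0$ and $R_0$. By (F1), the induced maps of $\Gamma_i$ on $X_i$ satisfy (Q1) and (Q2).

**Lemma 3.** *A Lie foliation with $L_e$ quasi-isometric to $X$ gives maps satisfying (Q1)–(Q3).*

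*Proof.* As in [MN, §3], choose a smooth metric on $M$ making $D$ a Riemannian submersion onto a left-invariant metric on $G$. Horizontal transport along a path of length $\ell$ in $G$ moves points by at most $\ell$. It is $e^{a\ell}$-bi-Lipschitz between fibres, where $a$ bounds the second fundamental form of the leaves.

Let $\hat\gamma:L_e\to L_e$ be $\gamma$ followed by transport along a shortest path from $h(\gamma)$ to $e$. Then
$$d_{\widetilde M}(\hat\gamma x,\gamma x)\le d_G(h(\gamma),e).\tag{1}$$
The set of pairs in a common fibre at $\widetilde M$-distance at most $R$ is compact modulo $\Gamma$. Leafwise distance is locally bounded on this set, since $D$ is a bundle with connected fibres. It is therefore bounded, and (1) gives (Q1).

Fix $x_0\in L_e$. Each $x\in L_e$ is within $\operatorname{diam}M$ of some $\gamma x_0$. Applying $D$ gives $d_G(h(\gamma),e)\le\operatorname{diam}M$, so (Q2) follows. Condition (Q3) follows from (1) and proper discontinuity. Finally, conjugate by a quasi-isometry $L_e\to X$. ∎

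**Lemma 4.** *Assume (Q1)–(Q3). If $X_i$ has rank one, then $\theta_i(\Gamma_i)$ has no fixed point in $\partial X_i$.*

*Proof.* Replace $\Gamma$ by $\Gamma_i$ and write $X=X_i\times Y$. Suppose $\xi$ is fixed. Let $\Omega_t$ be the half-ball of points $x\in X_i$ with $d(x,o_i)\le t$ and $\angle_{o_i}(x,\xi)\ge\pi/2$. For these points, the ray $[x,\xi)$ passes uniformly close to $o_i$. Put
$$S_t=\{\gamma\in\Gamma[C_0]: d(\hat\gamma o,\Omega_t\times\{o_Y\})\le R_0\}.$$
By (Q2), $|S_t|$ grows at least exponentially.

Let $\gamma\in S_t$, with $\hat\gamma o$ near $(x,o_Y)$. The map $\widehat{\gamma^{-1}}$ is uniformly close to a product $\phi\times\psi$, where $\phi(x)$ is near $o_i$, $\psi(o_Y)$ is near $o_Y$, and $\phi(\xi)=\xi$. By the Morse lemma, $\phi(o_i)$ is near $[o_i,\xi)$. Hence $\widehat{\gamma^{-1}}o$ lies in a bounded neighbourhood of an initial segment of $[o_i,\xi)\times\{o_Y\}$ of length $O(t)$.

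By (Q1) and (Q3), a unit ball contains $\hat\beta o$ for a uniformly bounded number of $\beta\in\Gamma[C_0^{-1}]$. Thus $|S_t|=O(t)$, a contradiction. ∎

## 3. A Tukia theorem without uniformity

**Theorem 5.** *Let $X$ be a real or complex hyperbolic space of real dimension at least $3$. Assume (Q1) and (Q2). Then $\theta(\Gamma)$ fixes a point of $\partial X$, or it is conjugate in $\mathrm{QI}(X)$ to a subgroup of $H$.*

### Conformal structures

Write $\partial X=N\cup\{\infty\}$, where $N$ is $\mathbb R^m$ with $m\ge2$, or the Heisenberg group of dimension $2m+1$. Let $\mathcal A\subset\mathrm{QI}(X)$ be the group of graded automorphisms of $N$. The group $H$ contains the left translations, the dilation $\delta$ of ratio $1/2$, and the rotation group $\mathrm{SO}(m)$, respectively $\mathrm U(m)$.

Let $p_0$ be the standard conformal class of inner products on the horizontal layer of $N$, and let $\mathcal P$ be its $\mathcal A$-orbit. Then $\mathcal P$ is $\mathrm{SL}_m(\mathbb R)/\mathrm{SO}(m)$ or $\mathrm{Sp}_{2m}(\mathbb R)/\mathrm U(m)$. It is a Hadamard manifold on which $\mathcal A$ acts isometrically.

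A *structure* is an essentially bounded measurable map $c:N\to\mathcal P$. Structures form a complete metric space under the essential supremum distance $d_\infty$. We regard points of $\mathcal P$ as constant structures. Convergence in measure refers to the round measure on $\partial X$.

Boundary maps of quasi-isometries are quasiconformal. We use two standard facts about them.

**(A1)** Each $\phi\in\mathrm{QI}(X)$ preserves null sets and has a Pansu differential $\phi'(x)\in\mathcal A$ almost everywhere. The formula $(\phi^*c)(x)=\phi'(x)^*c(\phi x)$ defines an isometric right action on structures. The quantity $d_\infty(\phi^*p_0,p_0)$ is bounded on uniform families, and it vanishes exactly when $\phi\in H$. See [Mo, Pa, KR].

**(A2)** Let a uniform sequence $\phi_n$ converge to $\phi$ in $\operatorname{Homeo}(\partial X)$.

* (i) If the measure of $E_n$ tends to $0$, so does that of $\phi_n^{-1}(E_n)$.
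* (ii) If $\phi_n^*p_0\to p_0$ in measure, then $\phi\in H$.

These are the limit lemmas behind the theorems of Tukia and Chow; see also [DFX, §3]. To recall their proof, the reverse Hölder inequality [Geh, KR] makes the Jacobians of $\phi_n^{\pm1}$ equi-integrable away from $\infty$ and $\phi^{\mp1}(\infty)$. This gives (i). In (ii) it gives $\int_B\|\phi_n'\|^Q=|\phi_n(B)|+o(1)$ on small balls, where $Q$ is the homogeneous dimension. Lower semicontinuity yields $\|\phi'\|^Q\le\operatorname{Jac}\phi$ almost everywhere, so $\phi^*p_0=p_0$.

**Lemma 6.** *Let $b\in\mathcal P$ and $s\in H$, with $s(\infty)\neq\infty$. If $s^*b$ is constant, then $b=p_0$.*

*Proof.* The structure $b$ is invariant under $N$ and under $sNs^{-1}$. These opposite horospherical subgroups generate the identity component of $H$. So $b$ is invariant under the rotation group, which acts irreducibly on the horizontal layer. ∎

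In the rest of this section we write $\gamma$ for $\theta(\gamma)$. The next lemma is a weighted version of the Sullivan–Tukia construction of an invariant structure.

**Lemma 7.** *There is a structure $c$ such that $\{\gamma^*c:\gamma\in\Gamma[C]\}$ is totally bounded for $d_\infty$, for every compact $C\subset G$.*

*Proof.* Let $U$ be a compact neighbourhood of $e$. Choose $R$ with $d_\infty(\gamma^*p_0,p_0)\le R$ for $\gamma\in\Gamma[U^2]$. Let $\mathcal B\subset\mathcal P$ be the closed $R$-ball about $p_0$. Choose a continuous $\psi:G\to[0,\infty)$, supported in $U$, with $\psi(e)>4R^2$.

Since $\Gamma$ is countable, we may work on an invariant conull set where these bounds and the chain rule hold. Define
$$E_x(p)=\sup_{\gamma\in\Gamma[U]}\Big(d\big(p,(\gamma^*p_0)(x)\big)^2+\psi(h(\gamma))\Big).$$
Along a geodesic $p_t$ from $p$ to $q$, the CAT(0) inequality gives
$$E_x(p_t)\le(1-t)E_x(p)+tE_x(q)-t(1-t)d(p,q)^2.$$
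So $E_x$ has a unique minimizer $c(x)$, measurable in $x$, and
$$E_x(p)\ge E_x(c(x))+d(p,c(x))^2.\tag{2}$$
Projection to $\mathcal B$ does not increase $E_x$, so $c(x)\in\mathcal B$.

Let $\beta\in\Gamma[U]$. By the chain rule, $(\beta^*c)(x)$ minimizes
$$E'_x(p)=\sup_{\gamma\in\Gamma[Uh(\beta)]}\Big(d\big(p,(\gamma^*p_0)(x)\big)^2+\psi(h(\gamma)h(\beta)^{-1})\Big).$$
This minimizer also lies in $\mathcal B$ and satisfies the analogue of (2).

For $p\in\mathcal B$, both suprema are unchanged if taken over all of $\Gamma[U^2]$. Indeed, the added terms are at most $4R^2$, while each supremum is at least $\psi(e)$. Hence on $\mathcal B$,
$$|E_x-E'_x|\le\varepsilon(\beta):=\sup_{g\in G}|\psi(g)-\psi(gh(\beta)^{-1})|.$$
Adding (2) and its analogue gives $d_\infty(\beta^*c,c)^2\le\varepsilon(\beta)$. This tends to $0$ as $h(\beta)\to e$.

Given $\epsilon>0$, choose an open neighbourhood $V$ of $e$ with $d_\infty(\beta^*c,c)<\epsilon$ on $\Gamma[V]$. Since $C\cap\overline{h(\Gamma)}$ is compact, finitely many sets $\Gamma[V]\gamma_j$ cover $\Gamma[C]$. If $\gamma=\beta\gamma_j$ with $\beta\in\Gamma[V]$, then $d_\infty(\gamma^*c,\gamma_j^*c)<\epsilon$. ∎

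### Proof of Theorem 5

Take $c$ from Lemma 7. The countably many structures $\gamma^*c$ have a common point of approximate continuity. After conjugating by a translation and an element of $\mathcal A$, we may assume that this point is $0$ and that $c(0)=p_0$. Thus $(\delta^n)^*c\to p_0$ in measure, and each sequence $(\delta^n)^*\gamma^*c$ converges in measure to a constant.

The structures whose pullbacks by $\delta^n$ converge in measure to a constant form a $d_\infty$-closed set. Total boundedness therefore gives:

$(*)$ If $C$ is compact and $\beta_n\in\Gamma[C]$, then a subsequence of $(\delta^n)^*\beta_n^*c$ converges in measure to a constant.

By (Q2), choose $\gamma_n\in\Gamma[C_0]$ with $d(\hat\gamma_no,\delta^no)\le R_0$. By (F3), the uniform sequence $f_n=\gamma_n^{-1}\delta^n$ has a subsequence converging to some $f\in\mathrm{QI}(X)$. Restrict to this subsequence, and put $\Delta=f^{-1}\theta(\Gamma)f$.

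*Claim: $\phi^*p_0$ is constant for every $\phi\in\Delta$.*

Write $\phi=f^{-1}\gamma f$. It is the limit of the uniform sequence
$$\phi_n=f_n^{-1}\gamma f_n=\delta^{-n}\beta_n\delta^n,\qquad \beta_n=\gamma_n\gamma\gamma_n^{-1}\in\Gamma[C_0h(\gamma)C_0^{-1}].$$
We have $\phi_n^*(\delta^n)^*c=(\delta^n)^*\beta_n^*c$. By $(*)$, along a further subsequence this converges in measure to a constant $A^*p_0$, with $A\in\mathcal A$.

The distance at $x$ between $\phi_n^*(\delta^n)^*c$ and $\phi_n^*p_0$ equals the distance at $\phi_n(x)$ between $(\delta^n)^*c$ and $p_0$. By (A2)(i), it tends to $0$ in measure. Hence $(\phi_nA^{-1})^*p_0\to p_0$ in measure, and (A2)(ii) gives $\phi A^{-1}\in H$. This proves the claim.

Now let $\phi=sA\in\Delta$, with $s\in H$ and $A\in\mathcal A$. Suppose $\phi(\infty)\ne\infty$, so that $s^{-1}(\infty)\neq\infty$. By the claim for $\phi^{-1}$, the structure $(s^{-1})^*(A^{-1})^*p_0$ is constant. Lemma 6 gives $(A^{-1})^*p_0=p_0$, so $\phi\in H$.

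Thus $\Delta$ is the union of $\Delta\cap H$ and the stabilizer of $\infty$. A group is never the union of two proper subgroups. So $\Delta\subset H$ or $\Delta$ fixes $\infty$. ∎

## 4. Hyperbolic plane factors

Assume (Q1)–(Q3). Call $X_i$ *rigid* if $\theta_i(\Gamma_i)$ is conjugate in $\mathrm{QI}(X_i)$ into $\operatorname{Isom}(X_i)$. By (F2), Lemma 4 and Theorem 5, every factor other than $\mathbf H^2$ is rigid.

Now let $X_i=\mathbf H^2$, so that $\mathrm{QI}(X_i)$ is the group of quasisymmetric homeomorphisms of $S^1$. Let $\overline\Gamma$ be the closure of $(\theta_i,h)(\Gamma_i)$ in $\operatorname{Homeo}(S^1)\times G$. For compact $C$, the maps $\phi$ with $(\phi,g)\in\overline\Gamma$ and $g\in C$ form a uniform family. So $\overline\Gamma$ is locally compact by (F3). Put
$$G'=\{g:(\mathrm{id},g)\in\overline\Gamma\},\qquad J=\overline\Gamma/(\{\mathrm{id}\}\times G').$$
The locally compact group $J$ acts continuously and faithfully on $S^1$. Since $\Gamma_i$ has dense image in $\overline\Gamma$, the factor $X_i$ is non-discrete exactly when $J$ is non-discrete. Locally compact groups of circle homeomorphisms are used in a similar way by Furman [Fu].

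**Proposition 8.** *A non-discrete factor $\mathbf H^2$ is rigid.*

*Proof.* By (Q2) and (F3), for each $\xi\in S^1$ some sequence in $\theta_i(\Gamma_i)$ collapses the complement of one point to $\xi$. Together with Lemma 4, this shows that the action on $S^1$ is minimal.

A nontrivial compact group of circle homeomorphisms is conjugate into $\mathrm O(2)$. It contains an element that reverses orientation or has rotation number in $[1/3,2/3]$, so it cannot lie near the identity. Hence $J$ has no small subgroups, and is a Lie group.

The identity component $J^0$ is nontrivial. Its fixed set is $\Gamma_i$-invariant, hence empty, so $J^0$ is transitive. By the classification of faithful transitive actions [Gh, §4.1], $J^0$ is topologically conjugate to the rotation group or to a finite cover of $\mathrm{PSL}_2(\mathbb R)$.

For the rotation group or a cover of degree at least two, $J$ would normalize a nontrivial finite group acting freely. It would permute the orbits of this finite group, whose diameters are bounded below. This contradicts the collapsing property. So $fJ^0f^{-1}=\mathrm{PSL}_2(\mathbb R)$ for some homeomorphism $f$, and $fJf^{-1}$ lies in the normalizer $\mathrm{PGL}_2(\mathbb R)$. It remains to show that $f$ is quasisymmetric.

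Let $\kappa(j)$ be the logarithm of the least dilatation of a quasiconformal extension of $j$ to the disk. This function is symmetric and subadditive. It is bounded on compact subsets of $J$, since these lift to compact subsets of $\overline\Gamma$. It is also bounded on $\theta_i(\Gamma_i[C_0])$, which is not relatively compact. As $[J:J^0]\le2$, there are $j_n\to\infty$ in $J^0$ with $\kappa(j_n)$ bounded.

We now use an argument about length functions, as in [Co]. Identify $J^0$ with $\mathrm{PSL}_2(\mathbb R)$, and let $K$ be the stabilizer of $z\in\mathbf H^2$. As $k$ ranges over $K$, the distance $d(z,j_nkj_n^{-1}z)$ takes every value in $[0,2d(z,j_nz)]$. Hence
$$J^0=\bigcup_nKj_nKj_n^{-1}K,$$
so $\kappa$ is bounded and $J^0$ is uniform.

Let $q$ be a quadruple in the $\mathrm{PSL}_2(\mathbb R)$-orbit of $(-1,0,1,\infty)$. Choose $j\in J^0$ taking its first three points to $(-1,0,1)$. By uniformity, $jq$ lies in a fixed compact set of distinct quadruples. The same is then true of $fjq$, which has the same cross-ratio as $fq$. This is the Beurling–Ahlfors condition, so $f$ is quasisymmetric. ∎

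**Proposition 9.** *Under hypothesis (c) of Theorem 1, every factor is rigid.*

*Proof.* By the above, we may assume that $X_i=\mathbf H^2$ and $J$ is discrete. Write $X=X_i\times Y$, where $Y$ is unbounded by hypothesis. Since $G$ is connected, $h(\Gamma_i)$ is still dense. It normalizes the closed subgroup $G'$, so $G'$ is normal. Thus $G'$ is discrete or equal to $G$.

Suppose $G'$ is discrete. Then $\overline\Gamma$ is discrete. By (Q2), infinitely many $\gamma\in\Gamma_i[C_0]$ have $\hat\gamma o$ within $R_0$ of $\{o_i\}\times Y$. By (F3), their image in $\overline\Gamma$ is relatively compact, hence finite. So $\ker h$ is infinite, contrary to (c).

Therefore $G'=G$. Then $(\theta_i(\gamma),e)\in\overline\Gamma$ for every $\gamma\in\Gamma_i$, so $\theta_i(\Gamma_i)$ is uniformly quasisymmetric. It is cocompact on triples by (Q2). Such a group is quasisymmetrically conjugate to a Möbius group [Ga, CJ, Ma; see also KL2]. ∎

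## 5. The lattice and the pullback

Under each hypothesis of Theorem 1, all factors are now known to be rigid.

**Proposition 10.** *Assume (Q1)–(Q3) and that every factor is rigid. There are $\rho:\Gamma\to H$ and a quasi-isometry $f$ such that $d(f\hat\gamma,\rho(\gamma)f)$ is bounded on each $\Gamma[C]$. The homomorphism $(\rho,h)$ has finite kernel, and its image is a uniform lattice in $H\times\overline{h(\Gamma)}$.*

*Proof.* By (F1),
$$\mathrm{QI}(X)/H=\prod_i\mathrm{QI}(X_i)/\operatorname{Isom}(X_i),$$
and $\Gamma$ acts on this product, permuting coordinates. For one index $i$ in each $\Gamma$-orbit, choose a point of the $i$-th coordinate space fixed by $\Gamma_i$. Transport it by $\Gamma$ to the other indices in the orbit (compare [KL2]). This gives a $\Gamma$-fixed point, hence $f$ and $\rho$. The distances $d(f\hat\gamma,\rho(\gamma)f)$ are finite, so they are bounded on $\Gamma[C]$ by the remark after (F3).

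It follows that the maps $\rho(\gamma)$ satisfy (Q2) and (Q3). Condition (Q3) gives finite kernel and discrete image. For cocompactness, take $(a,g)\in H\times\overline{h(\Gamma)}$. A first translation by $\Gamma$ puts $g$ in a fixed compact neighbourhood of $e$. By (Q2), a second translation by $\Gamma[C_0^{-1}]$ puts $a(o)$ in a fixed ball. ∎

*Proof of Theorem 1(1).* Since $M$ is compact, $\overline{h(\Gamma)}$ is cocompact in $G$. Lemma 3 and Proposition 10 give the lattice. They also give a quasi-isometry $q:L_e\to X$ with $d(q\hat\gamma,\rho(\gamma)q)$ bounded on each $\Gamma[C]$.

The bundle $\widetilde M\times_\rho X\to M$ has contractible fibres, so it has a smooth section. This is a smooth equivariant map $u:\widetilde M\to X$, Lipschitz by cocompactness.

Each $x\in L_e$ is uniformly close to $\gamma x_0$ and $\hat\gamma x_0$ for some $\gamma\in\Gamma[C_0]$. Up to bounded errors,
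$$u(x)\approx\rho(\gamma)u(x_0)\approx\rho(\gamma)q(x_0)\approx q(\hat\gamma x_0)\approx q(x).$$
So $u|L_e$ is a quasi-isometry. Horizontal transport gives uniform constants for $u|L_g$ with $g$ in a compact set, and equivariance gives them for all $g$. ∎

*Proof of Theorem 1(2).* The group $\rho(\Gamma)$ is finitely generated and linear. By Selberg's lemma, some finite-index $\Gamma'<\Gamma$ has $\rho(\Gamma')$ torsion-free. Put $\Lambda=(\rho,h)(\Gamma')$. A stabilizer for the action of $\Lambda$ on $X\times G$ is finite and embeds in $\rho(\Gamma')$, so the action is free.

The map $(u,D)$ descends to $\Gamma'\backslash\widetilde M\to\Lambda\backslash(X\times G)$. It is transverse to the foliation because $D$ is a submersion. The preimage of the leaf covered by $X\times\{g\}$ is the leaf covered by $L_g$. ∎

## 6. Smooth conjugacy

We prove Theorem 1(3). Let $\sigma$ be the given continuous metric, and put $H^*=\prod_i\operatorname{Isom}(X_i)$. Then $H^*\subset\operatorname{Isom}(X')\subset H$, with finite indices.

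**Step 1: charts.** A *chart* of $L_g$ is a map $\iota=\iota'a$, where $a\in H$ and $\iota':X'\to(L_g,\sigma)$ is an isometry. Call it *adapted* if the quasi-isometry $u\iota$ preserves every factor. Every point of $\widetilde M$ equals $\iota(o)$ for some adapted chart. Two adapted charts of one fibre differ by an element of $H^*$.

By continuity of $\sigma$ and compactness of $M$, horizontal transport along short paths is $(1+o(1))$-bi-Lipschitz for $\sigma$. By Arzelà–Ascoli, adapted charts $\iota_n$ with $\iota_n(o)$ convergent have a subsequence converging locally uniformly to a chart. The limit is adapted, because the constants in (F1) are uniform.

For a rank-one factor, let $w_i(\iota)$ be the boundary map of the $i$-th factor of $u\iota$. It depends continuously on $\iota$, by the Morse lemma.

**Step 2: $w_i(\iota)$ is induced by an isometry if $X_i\ne\mathbf H^2$.** This is a version of Mostow's argument. By (F2), we may assume that $X_i$ is real or complex hyperbolic. We use the notation of §3 for $X_i$.

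For an adapted chart $\iota$ of $L_g$, put
$$W(g)=[w_i(\iota)^{-1}]\in\operatorname{Isom}(X_i)\backslash\operatorname{Homeo}(\partial X_i).$$
The target is Hausdorff, and $W$ is well defined and continuous by Step 1. For $\gamma\in\Gamma^*=\rho^{-1}(H^*)$, we have $W(h(\gamma)g)=W(g)\rho(\gamma)_i^{-1}$. So $(a,g)\mapsto W(g)a_i$ descends to the compact space $\Gamma^*\backslash(H^*\times G)$, which has a right-invariant probability measure.

Let $w$ be a representative of $W(g)a_i$ fixing $0$. By (A1) and Fubini's theorem, for almost every $(a,g)$ the map $w$ has a differential $A\in\mathcal A$ at $0$. Then $\delta^{-n}w\delta^n\to A$ locally uniformly on $N$. Since these are homeomorphisms of the sphere, the convergence is uniform on $\partial X_i$. Thus $[w]\delta^n\to[A]$.

By Poincaré recurrence, for almost every $(a,g)$ a subsequence of $[w]\delta^n$ tends to $[w]$. Hence $[w]=[A]$, and $w^*p_0$ is constant.

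Fix $s\in\operatorname{Isom}(X_i)$ moving $\infty$. For almost every $(a,g)$ the same conclusion holds at $(as,g)$, so $s^*w^*p_0$ is also constant. Lemma 6 and (A1) show that $w$ is induced by an isometry. So $W$ is trivial almost everywhere, and hence everywhere.

**Step 3: a continuous conjugacy.** For an adapted chart, define $E(\iota)=\prod_iE_i(\iota):X\to X$ as follows.

* If $X_i\neq\mathbf H^2$, let $E_i(\iota)$ be the isometry at bounded distance from the $i$-th factor of $u\iota$.
* If $X_i=\mathbf H^2$, let $E_i(\iota)$ be the Douady–Earle extension of $w_i(\iota)$.

The Douady–Earle extension is a diffeomorphism, is natural under isometries, and depends continuously in the $C^\infty$ topology on the boundary map [DE]. The isometric factors depend continuously on $\iota$ by the uniform distance bound and uniqueness. So $E(\iota)$ is a diffeomorphism depending continuously on $\iota$ in the local $C^\infty$ topology.

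By naturality, $v|L_g=E(\iota)\iota^{-1}$ defines a $\rho$-equivariant map $v:\widetilde M\to X$, independent of the charts. It is continuous by Step 1.

**Step 4: smoothing.** Use the smooth metric of Lemma 3 on the leaves. Fix a smooth bump function $\chi\ge0$ equal to $1$ near $0$. For small $r$, define $v_r(x)$ as the barycentre $z\in X$ determined by
$$\int_{L_{D(x)}}\chi\big(d(x,y)/r\big)\,\exp_z^{-1}(v(y))\,dy=0.\tag{3}$$
The map $v_r$ is equivariant. By the implicit function theorem it is leafwise smooth, and it and its leafwise derivative are continuous on $\widetilde M$.

We claim that $v_r$ is a leafwise immersion for small $r$. Otherwise, by cocompactness, there are $r_n\to0$ and $x_n\to x$ with the leafwise derivative of $v_{r_n}$ singular at $x_n$. After passing to a subsequence, choose convergent adapted charts with $\iota_n(o)=x_n$. Use normal coordinates at $x_n$, $o$ and $v(x_n)$, rescaled by $1/r_n$.

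The rescaled $\sigma$-distances converge to the Euclidean distance of $\sigma_x$. So the rescaled maps $\iota_n^{-1}$ subconverge, locally uniformly, to a linear isomorphism. Since $E(\iota_n)$ converges in $C^1$ to a diffeomorphism, the rescaled maps $v$ also subconverge to a linear isomorphism $A$.

The derivatives of (3) in $x$ and $z$ involve no derivative of $v$. Therefore the rescaled $v_{r_n}$ converge in $C^1$ to the Euclidean mollification of $A$, which is $A$. This contradicts singularity and proves the claim.

Fix such an $r$, and view $v_r$ as a section of $\widetilde M\times_\rho X\to M$. By convolution in foliation charts and a partition of unity, approximate it by a smooth section $v'$, uniformly together with its leafwise first derivatives. Then $v'$ is still a leafwise immersion, so
$$(v',D):\widetilde M\to X\times G$$
is an equivariant local diffeomorphism. It is proper, because $\Gamma$ acts cocompactly on the source and properly on the target. Hence it is a covering. The target is simply connected, so it is a diffeomorphism. In particular $\Gamma$ acts freely on $X\times G$, and the quotient map is the required conjugacy. ∎

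## 7. Proof of Theorem 2

**The manifold.** The field $k=\mathbb Q(\sqrt[3]2)$ has one real place and one complex place. The norm-one group of an order in the Hamilton quaternions over $k$ embeds as a uniform lattice in $\mathrm{SL}_2(\mathbb C)$ [MR, §8.2]. It also embeds in $\mathrm{SU}(2)$, through the real place.

By Agol's theorem, closed hyperbolic $3$-manifolds virtually fibre and have large fundamental group [Ag, Theorem 9.2]. Passing to a finite-index subgroup, we obtain a closed hyperbolic $3$-manifold $V$ such that:

* $V$ fibres over the circle, and $b_1(V)\ge2$;
* there is an injective homomorphism $\tau:\pi=\pi_1V\to\mathrm{SU}(2)$.

Let $\omega_0$ be the integral closed $1$-form defining the fibration. The space of hyperbolic metrics on the fibre is connected, so $V$ has a smooth metric giving every fibre curvature $-1$.

Take a closed $1$-form $\omega_1$ whose class is integral and independent of $[\omega_0]$. For small irrational $\epsilon$, the form $\omega=\omega_0+\epsilon\omega_1$ is nonsingular and has dense periods. By the Gauss equation its leaves have curvature at most $-1/2$, so they are conformally hyperbolic. By Candel's theorem [Ca], their Poincaré metrics form a continuous, leafwise smooth metric. If $t:\widetilde V\to\mathbb R$ is a primitive of $\omega$, the fibres of $t$ are the universal covers of these leaves. They are therefore isometric to $\mathbf H^2$.

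Put $G=\mathbb R\times\mathrm{SU}(2)$ and
$$M=\pi\backslash(\widetilde V\times\mathrm{SU}(2)),\qquad D(x,a)=(t(x),a),\qquad h(\gamma)=\Big(\int_\gamma\omega,\ \tau(\gamma)\Big),$$
where $\pi$ acts on $\mathrm{SU}(2)$ by left multiplication through $\tau$. This defines a $G$-Lie foliation on a closed $6$-manifold. Since $h$ is injective, each leaf is isometric to a fibre of $t$, hence to $\mathbf H^2$.

**Minimality.** Proper closed subgroups of $\mathrm{SU}(2)$ are virtually abelian, and $[\pi,\pi]$ is not. So $h([\pi,\pi])$ is dense in $\{0\}\times\mathrm{SU}(2)$. The periods of $\omega$ are dense in $\mathbb R$, so $h(\pi)$ is dense in $G$.

**Non-homogeneity.** It suffices to show that no finite-index subgroup of $h(\pi)$ is the holonomy group of a homogeneous foliation $\Lambda\backslash T/K$. Suppose one is. Pull back to a component of $\Lambda\backslash T$ and pass to the universal cover of $T^0$. This changes the holonomy group only by finite index. We obtain a connected Lie group $T$, a uniform lattice $\Lambda$, and a surjection $q:T\to G$ with $q(\Lambda)$ of finite index in $h(\pi)\cong\pi$.

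Let $R$ be the product of the solvable radical of $T$ and the compact factors of a Levi subgroup. Then $R$ is closed, normal and amenable, and $T/R$ is semisimple. Moreover $\Lambda\cap R$ is a lattice in $R$; see [Gen] for this classical theorem.

The group $q(\Lambda\cap R)$ is an amenable normal subgroup of the torsion-free non-elementary hyperbolic group $q(\Lambda)$, so it is trivial. The image of $R$ under $T\to G\to\mathbb R$ therefore carries a finite invariant measure, and is trivial. Thus the connected semisimple group $T/R$ surjects onto $\mathbb R$, which is impossible. ∎

**Sharpness.** Let $Y$ be a symmetric space of non-compact type. Multiplying the leaves above by a closed manifold covered by $Y$ does not change the holonomy group. So Theorem 1 needs an extra hypothesis for every $X$ with a factor $\mathbf H^2$, as also follows from [HMM].

Simplicity of $G$ cannot be dropped from (c). Take the product of the foliation above with the suspension of $\tau$. It is minimal, its leaves are isometric to $\mathbf H^2\times\mathbf H^3$, and its holonomy group is $\pi\times\pi$. Finite-index subgroups of this group have no nontrivial amenable normal subgroup, so the same proof of non-homogeneity applies.
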